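\documentclass[10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\id}{id}

\title{Non-combability of $\SL_3(\Z)$ without length restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\SL_3(\Z)$ admits no synchronous combing, however long the combing lines are allowed to be. The theorem of Epstein and Thurston excludes only combings of subexponential length. The result follows from a unique continuation property: a Lipschitz self-map of $\SL_3(\Z)$ that fixes a large enough ball has infinite image. The proof rests on a rigidity theorem for the action of such maps on Legendrian polygons in the Heisenberg group.
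\end{abstract}

\tableofcontents

\section{Introduction}

Given a finitely generated group $\Gamma$ with word metric $d_\Gamma$, a \emph{(synchronous) combing} assigns to each $\gamma\in\Gamma$ a path $\sigma_\gamma:\mathbb N\to\Gamma$, starting at the identity and eventually equal to $\gamma$, in such a way that for some $L$
\begin{equation}\label{eq:combing}
d_\Gamma(\sigma_\gamma(t),\sigma_\gamma(t+1))\le 1,\qquad
d_\Gamma(\sigma_\gamma(t),\sigma_{\gamma'}(t))\le L\,d_\Gamma(\gamma,\gamma').
\end{equation}
A group with a combing is called \emph{combable}. This is a coarse form of contractibility, enjoyed by hyperbolic, CAT(0) and automatic groups (see \cite{Rees,Riley,EW}).

Epstein and Thurston \cite[Chapter~10]{ECHLPT} showed that the Dehn function of $\SL_3(\Z)$ is at least exponential. If the combing lines to the ball of radius $n$ have length at most $\Lambda(n)$, then the Dehn function is $O(n\Lambda(n))$ \cite{Riley}. Hence $\SL_3(\Z)$ has no combing of subexponential length. This is often quoted as non-combability, because the definition in \cite{ECHLPT} requires combing lines to be quasi-geodesic. That requirement is a real restriction: Bridson \cite{Bridson} constructed groups that satisfy \eqref{eq:combing} and have cubic Dehn function.

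Without a length restriction, the classical obstructions do not apply. A combable group is of type $F_\infty$ \cite{Alonso} and satisfies an exponential isoperimetric inequality \cite{Gersten}, and $\SL_3(\Z)$ has both properties \cite{BS}, \cite[5.A$_7$]{Gromov}. To our knowledge, whether $\SL_3(\Z)$ is combable in the sense of \eqref{eq:combing} has remained open.

The rigidity of $\SL_3(\Z)$ under quasi-isometries is well understood \cite{Eskin,Drutu}. However, the maps $\gamma\mapsto\sigma_\gamma(t)$ are only Lipschitz, and they collapse most of the group. For maps between flag manifolds of $\R^n$, Kleiner, M\"uller and Xie \cite{KMX} proved rigidity at low regularity when $n\ge4$. For $n=3$ the corresponding statement is false. Kleiner, M\"uller, Sz\'ekelyhidi and Xie \cite{KMSX} found bi-Lipschitz maps of the Heisenberg group whose differential preserves or exchanges its two line fields almost everywhere, and which do not respect the two foliations. A first order constraint of this kind is therefore not enough in our case.

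\subsection{Setting and main results}

From now on $\Gamma=\SL_3(\Z)$, with a fixed word metric.

\begin{thm}\label{thm:main}
The group $\SL_3(\Z)$ is not combable.
\end{thm}

For a combing, the map $\gamma\mapsto\sigma_\gamma(t)$ is $L$-Lipschitz and has finite image. It fixes any given ball once $t$ is large. So Theorem~\ref{thm:main} is a consequence of the next statement.

\begin{thm}\label{thm:UC}
For every $L$ there is a ball in $\Gamma$ such that every $L$-Lipschitz map $H:\Gamma\to\Gamma$ fixing this ball pointwise has infinite image.
\end{thm}

The map $H$ induces a self-map $F$ of the Heisenberg group, viewed as the space of flags of the affine plane. The map $F$ need not be Lipschitz, but it pulls back two area forms to bounded forms. The proof then has three steps.
\begin{enumerate}
\item Up to a negligible area, $F$ sends a long Legendrian hexagon to a Legendrian polygon with a \emph{bounded} number of edges.
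\item This bound forces every blow-down of $F$ to act on loops either trivially or as a multiple of a single affine map. In particular, $F$ cannot degenerate abruptly.
\item The variation of this affine map from one dyadic scale to the next is summable, so $F$ cannot degenerate slowly either.
\end{enumerate}

\begin{rem}
Combability passes to retracts and is invariant under quasi-isometry. Hence finite index subgroups of $\SL_3(\Z)$, as well as $\mathrm{GL}_3(\Z)$ and $\Z^3\rtimes\SL_3(\Z)$, are not combable. We make no claim about asynchronous combings, or about $\SL_n(\Z)$ for $n\ge4$.
\end{rem}

\begin{rem}
Two ingredients are classical. A bounded area form and logarithmic shortcuts along unipotent directions underlie the lower bound in \cite{ECHLPT}; for the shortcuts see also \cite{LMR}. Recovering a projective map from the preservation of incidence is the usual final step in higher rank rigidity, as in \cite{Eskin,Drutu}.
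\end{rem}

Section~\ref{sec:prelim} constructs $F$ and carries out the first step. Section~\ref{sec:blow} classifies the blow-downs. Section~\ref{sec:proof} contains the estimate across scales and the proof of Theorem~\ref{thm:UC}.

\section{Preliminaries}\label{sec:prelim}

In this section and in Section~\ref{sec:proof}, the letters $c,C$ denote positive constants depending only on $L$.

\subsection{The Heisenberg group as a space of flags}

Let $N$ be the group of upper unitriangular $3\times3$ matrices. We use the coordinates $q=(x,y,p)$, where $p,x,y$ are the entries $12$, $23$, $13$, so that
\[
(x,y,p)(x',y',p')=(x+x',\,y+y'+px',\,p+p').
\]
The fields $X=\partial_x+p\partial_y$, $P=\partial_p$, $Z=\partial_y$ and the form $\theta=dy-p\,dx$ are left-invariant. Let $d$ be the Carnot--Carath\'eodory distance of the frame $X,P$.

We regard $q$ as the flag $(z,\ell)$, where $z=\pi(q)=(x,y)$ and $\ell$ is the line through $z$ of slope $p$. The orbits of $X$ then correspond to the non-vertical lines, and the orbits of $P$ to the points. We call these orbits \emph{fibres}. Two distinct fibres meet only if they are an incident point and line. The involutive automorphism $\iota(x,y,p)=(p,px-y,x)$ exchanges the two families. Set
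\[
\omega=dx\wedge dy=dx\wedge\theta,\qquad \omega^*=\iota^*\omega=-dp\wedge\theta .
\]

The group $\mathcal G$ of projective collineations and correlations acts on the flag manifold of $\R P^2$, which contains $N$ as an open set. Let $\B\subset\mathcal G$ consist of the maps
\[
g(x,y,p)=\xi\cdot(ax,ab\,y,bp),\qquad \xi\in N,\quad a,b>0 .
\]
We call $(a,b)$ the \emph{linear part} of $g$ and write $J(g)=ab$. The map $g$ multiplies $\omega$ by $a^2b$ and $\omega^*$ by $ab^2$. The element with $\xi=q$ and $a=b=R$ is denoted $s_{q,R}$. Let $\widehat\B$ be the group obtained by allowing negative $a,b$ and composition with $\iota$. It consists exactly of the $g\in\mathcal G$ with $g(N)\subset N$.

For a Lipschitz $2$-chain $S$ in $N$ let $\|S\|=\int_S(|\omega|+|\omega^*|)$. For a $1$-cycle $c$ let $\Fill(c)=\inf\{\|S\|:\partial S=c\}$. Let $w(c):\R^2\to\Z$ be the winding number of $\pi c$, and let $w^*(c)=w(\iota c)$. By the area formula,
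\begin{equation}\label{eq:wind}
\|w(c)\|_{L^1}+\|w^*(c)\|_{L^1}\le\Fill(c).
\end{equation}

A \emph{polygon} is a closed path made of finitely many segments of orbits of $X$, $P$ and $Z$. It is \emph{Legendrian} if $Z$ does not occur. Let $\T\subset\R^6$ be the open set of ordered non-degenerate triangles with no vertical side. Each $T\in\T$ defines a Legendrian \emph{hexagon} $h_T$: lift the three sides to $X$-segments and join them by $P$-segments over the vertices. The group $\widehat\B$ maps hexagons to hexagons. Coning from a generic point of the plane shows that every Legendrian polygon is, as a cycle, a sum of hexagons.

\subsection{The map associated with $H$}

Let $Y$ be the symmetric space of positive definite $3\times 3$ matrices of determinant one, with base point $o$. Put $\Theta=\Z+\sqrt2$. An $X$-segment is \emph{admissible} if $p\in\Theta$ on it, and a $P$-segment is admissible if $x\in\Theta$ on it.

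The \emph{fin} over the plane $\{p=p_0\}$, $p_0\in\Theta$, is the set of points
\[
(x,y,p_0)\operatorname{diag}(e^{-t},e^t,1)\cdot o,\qquad t\ge0 .
\]
Its metric is uniformly bi-Lipschitz to
\begin{equation}\label{eq:fin}
dt^2+e^{-2t}dx^2+e^{2t}\theta^2 .
\end{equation}
The rows of the above matrix span the lattice of vectors
\[
\big(m_1e^{-t},\ (m_1p_0+m_2)e^t,\ m_1y+m_2x+m_3\big),\qquad m\in\Z^3 .
\]
Since $|m_1||m_1p_0+m_2|\ge c$ for $m_1\ne0$, its non-zero vectors are bounded below. By Mahler's criterion, all fins lie in a fixed open metric neighbourhood $\Omega$ of $\Gamma o$. We take $\Omega$ large enough to contain $No$.

The automorphism $\iota$ extends to $\SL_3(\R)$ as inverse transpose followed by conjugation by $\operatorname{antidiag}(1,-1,1)$. This extension preserves $\Gamma$ and $\mathrm{SO}(3)$. So there are also fins in $\Omega$ over the planes $\{x=x_0\}$, $x_0\in\Theta$. Every statement below has \emph{dual} versions, obtained by applying $\iota$ in the source or in the target.

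Let $H:\Gamma\to\Gamma$ be $L$-Lipschitz. Fix $0\le\chi\in C_c^\infty(Y)$ with $\sum_\gamma\chi(\gamma^{-1}v)\ge1$ on $\Omega$. For $v\in\Omega$, let $f(v)\in Y$ be the matrix
\[
\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}v)\;(H(\gamma)\gamma^{-1})\cdot v,
\]
normalized to have determinant one. Up to translations by $\Gamma$ in the source and the target, only finitely many such maps occur on a ball of fixed radius about a point of $\Gamma o$. Hence $\|df\|\le C$, and $f(\Omega)$ lies within distance $C$ of $H(\Gamma)o$. Moreover $f(v)=v$ if $H$ fixes every $\gamma$ with $\gamma o$ within distance $C$ of $v$.

Write the points of $Y$ as $\xi\,\mathsf a\cdot o$, with $\xi\in N$ and $\mathsf a=\operatorname{diag}(a_1,a_2,a_3)$ positive, and let $\Pi(\xi\,\mathsf a\cdot o)=\xi$. We define
\[
\hat F=\Pi\circ f:\Omega\to N,\qquad F(q)=\hat F(q\cdot o).
\]
If $H$ has finite image, then $F(N)$ is bounded.

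The projection $\Pi$ intertwines the isometry $\xi\,\mathsf a$ of $Y$ with an element of $\B$ of linear part $(a_2/a_3,a_1/a_2)$. This element multiplies $\omega$ by $a_3^{-3}$ and $\omega^*$ by $a_1^3$. At a point $\gamma o$, the number $a_3$ is the norm of the last row of $\gamma$, and $a_1^{-1}$ is the norm of the first column of $\gamma^{-1}$. Both are at least $1$. Therefore
\begin{equation}\label{eq:thick}
a_3^{-3}\le C,\qquad a_1^3\le C\qquad\text{on } f(\Omega).
\end{equation}
It follows that $\hat F^*\omega$ and $\hat F^*\omega^*$ have norm at most $C$ on $\Omega$. In particular, the coefficients of $F^*\omega$ and $F^*\omega^*$ in the basis $\omega,\omega^*,d\theta$ are bounded by a constant $C_0=C_0(L)\ge1$.

\subsection{Images of hexagons}

\begin{lem}\label{lem:short}
Let $U$ be the set of points joined to a given $v\in\Omega$ by a path in $\Omega$ of length at most $t$. Then the convex hull of $\pi\hat F(U)$ has area at most $Ce^{Ct}$. For each such path $\sigma$ there is a path $\sigma'$ with the same endpoints as $\hat F\sigma$, made of four segments of fibres, such that $\Fill(\hat F\sigma-\sigma')\le Ce^{Ct}$.
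\end{lem}

\begin{proof}
Write $f(v)=\xi\,\mathsf a\cdot o$ and apply $(\xi\,\mathsf a)^{-1}$. The path $\hat F\sigma$ becomes a path of Euclidean length at most $Ce^{Ct}$ from $0$ to some $(x,y,p)$. Take for $\sigma'$ the path through $0$, $(x-1,0,0)$, $(x-1,0,y)$, $(x,y,y)$, $(x,y,p)$, and fill by a Euclidean cone. Both estimates hold in these coordinates. By \eqref{eq:thick}, they persist when we apply $\xi\,\mathsf a$.
\end{proof}

\begin{lem}\label{lem:polygon}
There is $K=K(L)$ with the following property. For every hexagon $h$ with admissible edges of length at most $\Lambda$, where $\Lambda\ge2$, there is a Legendrian polygon $\Phi$ with at most $K$ edges and $\Fill(Fh-\Phi)\le C\Lambda$.
\end{lem}

\begin{proof}
Over each edge $e$ take the rectangle $e\times[0,\log\Lambda]$ in the fin. By \eqref{eq:fin} it has area at most $C\Lambda$, and its other three sides have total length at most $C\log\Lambda$. So $h$ is homologous in $\Omega$, through area $C\Lambda$, to a loop of length at most $C\log\Lambda$. Cut this loop into a bounded number of arcs, each so short that the bound in Lemma~\ref{lem:short} is at most $C\Lambda$. Then apply that lemma to each arc.
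\end{proof}

\section{Rigidity of blow-downs}\label{sec:blow}

A \emph{rescaling sequence} is a sequence of maps
\[
F_m=(g_ms_m)^{-1}\circ F^{(m)}\circ s_m,\qquad s_m=s_{q_m,R_m},\quad R_m\to\infty .
\]
Here each $F^{(m)}$ is associated with an $L$-Lipschitz map of $\Gamma$, and the $g_m\in\B$ have linear parts in a compact subset of $(0,\infty)^2$. In this section, constants may also depend on that compact set.

The forms $F_m^*\omega$ and $F_m^*\omega^*$ have bounded coefficients in the basis $\omega,\omega^*,R_m^{-1}d\theta$. Hence
\begin{equation}\label{eq:fillm}
\Fill(F_m\partial S)\le C\|S\|+CR_m^{-1}\int_S|d\theta| .
\end{equation}
The main result of this section is the following.

\begin{thm}\label{thm:blow}
Every rescaling sequence has a subsequence with a \emph{limit} $(n,k)\in\Z\times\widehat\B$, in the sense that for every polygon $c$
\[
w(F_mc)\to n\,w(kc),\qquad w^*(F_mc)\to n\,w^*(kc)\qquad\text{in }L^1_{\rm loc}(\R^2).
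\]
Suppose that two rescaling sequences $F_m$ and $\kappa_mF_m$, with $\kappa_m\in\B$, have limits $(n,k)$ and $(n',k')$, where $nn'\ne0$. Then $\kappa_m\to k'k^{-1}$.
\end{thm}

We obtain it by combining two propositions. The second one, applied with $\kappa_m=\id$, shows that the sum in the first has at most one term.

\begin{prop}\label{prop:sheets}
After passing to a subsequence, there is a finite formal sum $\sum n_g\,g$, with $g\in\widehat\B$ and $n_g\in\Z$, with the following properties. For every polygon $c$ we have $w(F_mc)\to\sum n_gw(gc)$ in $L^1_{\rm loc}$, and likewise for $w^*$. For every smooth compactly supported $1$-form $\alpha$ with $\theta\wedge d\alpha=0$,
\begin{equation}\label{eq:weak}
F_m^*d\alpha\rightharpoonup\sum n_g\,g^*d\alpha .
\end{equation}
\end{prop}

\begin{prop}\label{prop:unique}
Let $F_m$ and $F_m'=\kappa_mF_m$ be rescaling sequences with sums $\sum n_g\,g$ and $\sum n'_g\,g$. If $n_k\ne0$ and $n'_{k'}\ne0$, then $\kappa_m\to k'k^{-1}$.
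\end{prop}

We use the averaged homotopy operator of \cite[Section~4]{IL}. On a Euclidean ball, it assigns a primitive to each closed form, and it is bounded from $L^s$ to $W^{1,s}$ for $1<s<\infty$. Taking $s>3$ gives:
\begin{itemize}
\item[\textbf{(P)}] If uniformly bounded closed $2$-forms on a ball converge weakly, then they have primitives converging uniformly to a primitive of the limit. This primitive is zero if the limit is zero.
\end{itemize}

\subsection{Compactness}

\begin{lem}\label{lem:compact}
After passing to a subsequence, there are for every $T\in\T$ two functions $D_T,D^*_T$ and a locally finite $1$-cycle $\Phi_T$ in $N$, made of at most $K$ possibly unbounded segments of fibres, such that the following statements and their duals hold.
\begin{enumerate}
\item[(a)] $w(F_mh_T)\to D_T$ in $L^1_{\rm loc}$. The map $T\mapsto D_T$ is locally Lipschitz into $L^1$, and $\|D_T\|_{L^1}\le C\Fill(h_T)$.
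\item[(b)] $D_T$ is integer valued, $|D_T|\le K$, and $D_T$ is locally constant off at most $K$ lines. Its jump across a non-vertical line $\ell$ at $u\in\ell$ is the multiplicity of $\Phi_T$ along the $X$-fibre $\ell$ at the flag $(u,\ell)$.
\item[(c)] Every subsequence has a further subsequence along which there are Legendrian polygons $\Phi_m$, with at most $K$ edges, that converge edge by edge to $\Phi_T$ and satisfy $\Fill(F_mh_T-\Phi_m)\to0$.
\item[(d)] There are measurable families $\mu_q,\mu'_q$, $q\in N$, of signed measures on $\R^2$ of mass at most $C$, with the following property. For a.e.\ $T$ and every variation $\dot T$, inducing the field $V$ along $h_T$,
\begin{equation}\label{eq:var1}
dD_T(\dot T)=\sum_{X\text{-edges }e}\int_e\theta(V)\,\mu_q\,dx+\sum_{P\text{-edges }e}\int_e\theta(V)\,\mu'_q\,dp .
\end{equation}
The derivative is taken after pairing with test functions.
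\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that the abscissae of the vertices of $T$ and the slopes of its sides are rational. Choose multiples $R_m'$ of their common denominator with $R_m'-R_m$ bounded. Choose $q_m'$ at bounded distance from $q_m$, with coordinates $x,p\in\Theta$. Then $s_{q_m',R_m'}h_T$ has admissible edges, and it equals $s_mh_{T_m}$ with $T_m\to T$. Lemma~\ref{lem:polygon} and \eqref{eq:fillm} give polygons $\Phi_m$ with at most $K$ edges and $\Fill(F_mh_T-\Phi_m)\to0$.

By \eqref{eq:fillm} we also have $\Fill(F_mh_T-F_mh_{T'})\le C|T-T'|$ locally in $\T$, uniformly in $m$. So such polygons exist for every $T$.

Along a subsequence, each edge of $\Phi_m$ and its two projections converge locally, possibly to the empty set. The functions $w(\Phi_m)$ and $w^*(\Phi_m)$ are bounded by $K$, so we may assume that they converge in $L^1_{\rm loc}$. If the projections of $X$-edges converge to a non-vertical segment of positive length, then their slopes converge, and so do the edges themselves. This gives (b).

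A diagonal argument, the uniform Lipschitz bound and \eqref{eq:wind} give (a) for all $T$ at once. By (b), the cycle $\Phi_T$ is determined by $D_T$ and $D_T^*$, which gives (c).

For (d), we may assume that for each $\chi\in C_c^\infty(\R^2)$ the closed forms $F_m^*((\chi\circ\pi)\omega)$ converge weakly. The limit has no $d\theta$ component. It depends linearly on $\chi$, with coefficients bounded by $C\|\chi\|_\infty$. So we can write it as $\mu_q(\chi)\,\theta\wedge dx+\mu'_q(\chi)\,\theta\wedge dp$.

By \textbf{(P)}, this form locally has a continuous primitive $\beta$ with $\int\chi D_T=\oint_{h_T}\beta$. For mollifications of $\beta$, the variation of this integral is given by Cartan's formula. The evaluation map $(T,t)\mapsto h_T(t)$ is a submersion on each edge, so that formula passes to the limit in $L^1_{\rm loc}(\T)$. Since $\theta$ vanishes along $h_T$, we obtain \eqref{eq:var1}.
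\end{proof}

\subsection{Proof of Proposition~\ref{prop:sheets}}

We repeatedly use the fact that two Lipschitz functions have the same differential almost everywhere on the set where they agree.

\paragraph{Step 1: walls.}
The \emph{walls} of $D_T$ are the lines across which $D_T$ jumps on some segment. Consider the Borel set of those $T$ for which there are exactly $j$ walls. If $T'\to T$ within this set, the walls of $D_{T'}$ converge to those of $D_T$, because $D_T$ is locally constant off the limit lines.

Take a small disc that meets only one wall of $D_T$, on a segment where the jump is constant and non-zero. For $T'$ near $T$, the function $D_{T'}$ takes the same two values in this disc, separated by the corresponding wall. So the $L^1$ distance controls the distance between walls, and the walls are locally Lipschitz functions on our set. Near the intersections of walls, $D_T$ changes only on an area of second order. Hence, for a.e.\ $T$,
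\begin{equation}\label{eq:var2}
dD_T(\dot T)=\sum_{\text{walls }\lambda}n_\lambda\,v_\lambda\,\mathcal H^1|_\lambda .
\end{equation}
Here $n_\lambda$ is the jump, a step function on $\lambda$, and $v_\lambda$ is the normal velocity, an affine function on $\lambda$. A wall is \emph{moving} if its differential with respect to $T$ is non-zero.

\paragraph{Step 2: a moving wall depends on one edge.}
For an $X$-fibre $e$, let $\nu_e$ be the non-atomic part of $\int_e|\mu_q|(1+x^2)^{-1}dx$. For a $P$-fibre, use $\mu'_q$ and $p$ instead. We say that $e$ \emph{charges} a line $\lambda$ if $\nu_e(\lambda)>0$. Each fibre charges at most countably many lines. By \eqref{eq:var1} and \eqref{eq:var2}, for a.e.\ $T$ each moving wall is charged by one of the six fibres of $h_T$.

Suppose that a Lipschitz function $\lambda(T)$ is charged by the fibre $e(T)$ for all $T$ in a measurable set $E$. We claim that almost all of $E$ is covered by countably many sets on which
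\begin{equation}\label{eq:factor}
\lambda(T)=\psi(e(T)),\qquad \psi\text{ Lipschitz}.
\end{equation}
Indeed, take local coordinates $T=(e,\tau)$. For fixed $e$, the function $\lambda(e,\cdot)$ takes countably many values, so almost every $\tau$ lies in a level set of positive measure. By Fubini's theorem, for almost every random sequence $(\tau_i)$ the functions $\psi_i=\lambda(\cdot,\tau_i)$ prove the claim.

By duality, it suffices to study the case in which $e$ is a side line $\ell$ of $T$. Let $\psi$ be a Lipschitz function from lines to lines. For a.e.\ $T$ with $d\psi(\ell)\ne0$, no other fibre $e'$ of $h_T$ charges $\psi(\ell)$. Otherwise, by \eqref{eq:factor}, the differential of $\psi(\ell)$ would vanish on all variations fixing $e'$. One such variation rotates $\ell$ about a vertex of $T$. But a non-zero $d\psi(\ell)$ annihilates the rotation about at most one point of $\ell$, so this happens only on a null set.

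\paragraph{Step 3: the jump along a moving wall.}
Keep $\psi$ and $\ell$ as above, with $d\psi(\ell)\ne0$. A variation of $\ell$ is described by its vertical velocity $A(x)$, an affine function, and $\theta(V)=A$ on the corresponding edge. Let $v_A$ be the induced normal velocity of $\psi(\ell)$.

Let $\varsigma$ be the restriction of the measure $dx\otimes\mu_q$, where $q$ runs over the fibre $\ell$, to $\R\times\psi(\ell)$. We delete from $\psi(\ell)$ the countably many atoms that were discarded in the definition of $\nu_\ell$. Then $\varsigma$ gives no mass to the sets $\{x=\text{const}\}$ and $\{u=\text{const}\}$, where $u\in\psi(\ell)$.

Let the edge lie over the interval $I$, oriented by increasing $x$. Let $n_I$ be the jump of $D_T$ across $\psi(\ell)$; it is zero if this line is not a wall. By \eqref{eq:var1}, \eqref{eq:var2} and Step 2, for a.e.\ $\ell$ and a.e.\ $I$,
\begin{equation}\label{eq:edge}
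n_I\,v_A\,\mathcal H^1|_{\psi(\ell)}=\int_IA(x)\,\varsigma(dx,\cdot)\qquad\text{for all affine }A .
\end{equation}
Comparing $A=1$ with $A=x$ gives $\big(v_x(u)-x\,v_1(u)\big)\varsigma=0$.

If $v_1$ and $v_x$ are linearly dependent, the zero set of this factor is $\varsigma$-null. Then $\varsigma=0$ and $n_I=0$. Otherwise $d\psi(\ell)$ has rank two, and $\varsigma$ is carried by the graph of the projective bijection $x(u)=v_x(u)/v_1(u)$. Then \eqref{eq:edge} shows that
\begin{equation}\label{eq:mult}
n_I(u)=\vartheta(x(u))\,\mathbf 1_I(x(u)),
\end{equation}
where $\vartheta$ is an integer valued step function on $\ell$, independent of $I$. For $q=(z,\ell)$, let $u(q)\in\psi(\ell)$ be the point corresponding to $z$. From \eqref{eq:edge} and the bound on the mass of $\mu_q$ we also get
\begin{equation}\label{eq:jac}
|\vartheta|\,|v_1(u)|\,|du/dx|\le C .
\end{equation}

\paragraph{Step 4: moving walls are projective.}
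Let $E$ be the set of flags $q=(z,\ell)$ at which $\vartheta\ne0$. For a.e.\ $q\in E$, the point $u(q)$ is finite and the line $\psi(\ell)$ is non-vertical, because $d\psi$ has rank two.

Take a generic $T$ such that $h_T$ has a corner $q\in E$. By \eqref{eq:mult}, the multiplicity of $\Phi_T$ along the $X$-fibre $\psi(\ell)$ jumps at the flag $(u(q),\psi(\ell))$. Since $\Phi_T$ has no boundary, it contains a segment of the $P$-fibre $u(q)$. In other words, $u(q)$ is a wall of $D_T^*$.

This wall depends only on $q$, and it moves when $z$ slides along $\ell$. By the duals of Steps 2 and 3, it is a rank two function of a single fibre $e'$ of $h_T$. Every variation fixing $q$ must then fix $e'$, so $e'$ is $z$ or $\ell$. The sliding variation excludes $\ell$. Thus almost all of $E$ is covered by countably many sets $E'$ on which
\[
u(q)=\phi(z),\qquad \phi\text{ Lipschitz},\quad d\phi(z)\text{ invertible}.
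\]
Differentiating along $\ell$ shows that, after deleting a null set, $\psi(\ell)$ is the line through $\phi(z)$ in the direction $d\phi(z)(1,p)$. So for fixed $z$, the map $\ell\mapsto\psi(\ell)$ agrees on $E'$ with a projective bijection of pencils.

Suppose that $E'$ has positive measure. We may assume that every point $z$ occurring in $E'$ occurs with a set of lines of positive measure. By Fubini's theorem there are points $z_1,z_2$, and a set of points $z$ of positive measure, such that the four flags $(z_i,zz_i)$ and $(z,zz_i)$ lie in $E'$. For these $z$,
\[
\phi(z)=\psi(zz_1)\cap\psi(zz_2)
\]
agrees with a rational map $\phi_0$.

For a set of lines $\ell$ of positive measure, $\phi_0$ sends a subset of $\ell$ of positive length into a line. By analyticity, it sends every line into a line. Its Jacobian is not identically zero. The local fundamental theorem of projective geometry says that a local diffeomorphism of a connected planar domain which sends segments into lines is projective. Hence $\phi_0$ is a collineation $g$, and $(u(q),\psi(\ell))=g(q)$ on a subset of $E'$ of positive measure. By exhaustion, countably many collineations account for almost all of $E$.

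The dual cases yield collineations or correlations in the same way. We obtain countably many $g\in\mathcal G$ and, by Step 3 applied to each of them, measurable functions $\vartheta_g^X,\vartheta_g^P$ on $U_g=N\cap g^{-1}N$, such that for a.e.\ $T$
\begin{equation}\label{eq:decomp}
\Phi_T=\sum_g g_*(\vartheta_g\,h_T)+\Psi_T .
\end{equation}
Here the weight $\vartheta_g$ is $\vartheta^X_g$ on $X$-edges and $\vartheta^P_g$ on $P$-edges. Only finitely many terms are non-zero, and $\Psi_T$ is carried by fibres that are non-moving walls.

\paragraph{Step 5: the weights are constant.}
For a.e.\ $T$, the terms of \eqref{eq:decomp} are carried by pairwise disjoint unions of fibres. Indeed, let $g\ne\id$ and let $e,e'$ be fibres of $h_T$. That $g(e')$ be equal or incident to $e$ is a proper algebraic condition on $T$. Up to duality, there are two cases to check:
\begin{itemize}
\item a collineation with $g(z)\in\ell$ for all flags $(z,\ell)$ is the identity;
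\item a correlation with $z\in g(z)$ for all $z$ would be given by a skew-symmetric $3\times3$ matrix, which is singular.
\end{itemize}
Moreover, $g(e)$ is a rank two function of $T$. Differentiating shows that it cannot be equal or incident to a non-moving wall on a set of positive measure.

Consequently each term of \eqref{eq:decomp} has no boundary in $N$. So $\vartheta_g$ is constant on each component of $h_T\cap U_g$. It follows that $\vartheta_g^X=\vartheta_g^P$ a.e., and that $X\vartheta_g=P\vartheta_g=0$ in the sense of distributions. Since $Z=[P,X]$, the function $\vartheta_g$ is constant on each component of $U_g$.

Take a component on which $\vartheta_g\ne0$. After composing with $\iota$, we may assume that $g$ is a collineation. On this component, \eqref{eq:jac} says that the Jacobian of $g$ acting on points is bounded. Its dual says the same for $g$ acting on lines. The Jacobian of a projective map blows up at the points sent to infinity. So the component has no boundary in $N$. Hence $U_g=N$, $g\in\widehat\B$, and $\vartheta_g$ is a constant $n_g$. By \eqref{eq:decomp}, at most $K$ of these constants are non-zero.

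By \eqref{eq:var2}, the locally Lipschitz map $T\mapsto D_T-\sum n_gw(gh_T)$ has zero derivative a.e. It tends to zero as $h_T$ is shrunk by dilations, so it vanishes. The same holds for $D_T^*$, and therefore
\begin{equation}\label{eq:Phi}
\Phi_T=\sum n_g\,gh_T\qquad\text{for every }T\in\T .
\end{equation}

\paragraph{Step 6: general polygons.}
By additivity, the asserted convergence of winding numbers holds for Legendrian polygons. Given any polygon $c$, replace each $Z$-segment by $j^2$ equal commutators of $X$ and $P$. The resulting Legendrian polygon differs from $c$ by the boundary of a chain $S_j$ with $\|S_j\|=O(1/j)$. By \eqref{eq:fillm} and \eqref{eq:wind}, the convergence holds for $c$.

Let $\alpha$ be as in the proposition. Then $d\alpha$ is a bounded combination of $\omega$ and $\omega^*$, so $|\oint_c\alpha|\le C_\alpha\Fill(c)$ for every cycle $c$. Lemma~\ref{lem:compact}(c), \eqref{eq:Phi} and the same approximation give $\oint_cF_m^*\alpha\to\sum n_g\oint_cg^*\alpha$ for every polygon. By \textbf{(P)}, any weak limit of $F_m^*d\alpha-\sum n_gg^*d\alpha$ locally has a continuous primitive whose integrals over polygons vanish. Such a primitive is exact, so the limit is zero. This proves \eqref{eq:weak}.\qed

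\subsection{Proof of Proposition~\ref{prop:unique}}

Suppose the conclusion fails. Along a subsequence, $\kappa_m$ either converges to an element other than $k'k^{-1}$, or tends to infinity locally uniformly on $N$.

Fix a Euclidean ball $U\subset N$. We may assume that the push-forwards by $F_m$ of Lebesgue measure on $U$ converge vaguely to a finite measure $\nu$. By the differentiation theorem in the doubling space $(N,d)$, a.e.\ $q_0\in U$ satisfies
\begin{equation}\label{eq:density}
\nu\big(B_d(kq_0,s)\big)=O(s^4)\qquad\text{as }s\to0 .
\end{equation}
Choose a generic such $q_0$, and a Euclidean ball $B$ about $q_0$ of small radius $\tau$, so that:
\begin{itemize}
\item $2B\subset U$;
\item in each of the two sums, the sets $g(2B)$ have pairwise disjoint closures;
\item $\kappa_mk(2B)\cap k'(2B)=\varnothing$ for large $m$.
\end{itemize}

Fix disjoint hexagons $h_0,h_0'$ with linking number one, for instance a hexagon and a small hexagon around one of its $P$-edges. Fix compact spanning surfaces for them. Let $\zeta,\zeta'\in N$ be independent random elements with smooth densities, supported so near the identity that $\zeta h_0$ and $\zeta'h_0'$ remain linked. Put
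\[
h=s_{q_0,s}(\zeta h_0),\qquad h'=s_{q_0,s}(\zeta'h_0'),\qquad \beta=kh .
\]
For small $s$, both $h$ and $h'$ lie in $B$, together with their spanning surfaces. Each edge of $\beta$ lies on a random fibre whose law has density at most $Cs^{-3}$.

Averaging the spanning surface of $h'$ gives a smooth $1$-form $\alpha$, supported in $B$, with $\oint_c\alpha=\mathbb E\lk(c,h')$ for every cycle $c$. Since $h'$ is Legendrian, $\theta\wedge d\alpha=0$.

Let $W_m(\zeta)=\mathbb E_{\zeta'}\lk(\beta,F_mh')$. By the area formula,
\[
\mathbb E_\zeta|\lk(\beta,c)|\le Cs^{-3}\Fill(c)\qquad\text{for every cycle }c .
\]
So, by Lemma~\ref{lem:compact}(c) and \eqref{eq:Phi}, for fixed $\zeta'$ the number $\lk(\beta,F_mh')$ converges in mean to the intersection number of $\sum n_g\,gh'$ with the spanning surface of $\beta$. Only $g=k$ contributes. By dominated convergence, $|W_m|\to|n_k|\ge1$ in mean.

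For a.e.\ $\zeta$, the map $F_m$ is transverse to $\beta$, so $F_m^{-1}(\beta)$ is an oriented piecewise smooth curve without boundary. By the coarea formula, its expected Euclidean length in $U$ is at most
\[
Cs^{-3}\,\big|U\cap F_m^{-1}B_d(kq_0,Cs)\big| .
\]
By \eqref{eq:density}, the upper limit of this quantity as $m\to\infty$ is $O(s)$. Fix $s$ so that it is less than $\tau/4$. For large $m$ we can then choose $\zeta$ such that the length is less than $\tau$ and $|W_m(\zeta)|\ge1/2$.

Let $c_m$ be the union of the components of $F_m^{-1}(\beta)$ that meet $B$. They are too short to leave $2B$, so $c_m$ is a cycle in $2B$ of length less than $\tau$. Counting intersections with the spanning surface of $h'$ gives
\[
\Big|\oint_{c_m}\alpha\Big|=|W_m(\zeta)|\ge\tfrac12 .
\]

On the other hand, $\alpha'=k'_*\alpha$ vanishes on $F'_m(c_m)\subset\kappa_mk(B)$. By \eqref{eq:weak}, the differential of $F_m'^*\alpha'-n'_{k'}\alpha$ converges weakly to zero on $2B$. The lengths of the $c_m$ are bounded, so \textbf{(P)} yields $n'_{k'}\oint_{c_m}\alpha\to0$. This is a contradiction.\qed

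\section{Proof of Theorem~\ref{thm:UC}}\label{sec:proof}

Let $\B_1$ be the set of $g\in\B$ with $\frac14\le J(g)\le4$ and $a^2b,\,ab^2\le2C_0$. Its linear parts form a compact set. Fix a dense sequence $(T_j)$ in $\T$. For $q\in N$, $R>0$ and $g\in\B$, let $\tilde F=(gs_{q,R})^{-1}Fs_{q,R}$ and
\[
\mathcal E(q,R;g)=\sum_{i,j\ge1}2^{-i-j}\min\big\{1,\ \|w(\tilde Fh_{T_j})-w(h_{T_j})\|_{L^1(|z|\le i)}\big\}.
\]

\begin{defn}
An \emph{$\eps$-model} at $(q,R)$ is an element $g\in\B_1$ with $\mathcal E(q,R;g)\le\eps$. A pair $(q',R')$ is \emph{$M$-close} to $(q,R)$ if $d(q,q')\le MR$ and $R/M\le R'\le MR$.
\end{defn}

The next two lemmata are proved in Subsection~\ref{sec:aux}. The first is the finite scale form of Theorem~\ref{thm:blow}.

\begin{lem}\label{lem:models}
Given $\eta>0$ and $M\ge2$, there are $\eps>0$ and $r_0$, depending only on $L,\eta,M$, with the following property. Let $R\ge r_0$, let $g$ be an $\eps$-model at $(q,R)$, and let $(q',R')$ be $M$-close to $(q,R)$.
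\begin{enumerate}
\item[(a)] If $\frac12\le J(g)\le2$, there is an $\eps$-model at $(q',R')$.
\item[(b)] Every $\eps$-model $g'$ at $(q',R')$ satisfies $|J(g')-J(g)|\le\eta$, and $d(g'\xi,g\xi)\le\eta R$ whenever $d(q,\xi)\le MR$.
\item[(c)] The rectangle $S=q'\cdot([0,R]\times[0,R^2]\times\{0\})$ satisfies
\[
\int_{\pi gS}|w(F\partial S)|\ge\tfrac12\operatorname{area}(\pi gS),
\]
and the statement obtained by applying $\iota$ in both source and target also holds.
\item[(d)] The convex hull of $\pi F(N)$ has area at least $R^2$.
\end{enumerate}
\end{lem}

The second lemma says that the errors in (b) do not accumulate across scales. For $\rho\ge r_0$ set
\[
\mathcal P_\rho=\big\{(q,R):\ r_0\le R\le\rho,\ \ d(0,q)\le\rho+\sqrt{\rho R}\big\}.
\]

\begin{lem}\label{lem:drift}
One can choose $\eta\le\frac1{10}$ and $M$, and then $\eps$ and $r_0\ge 3$ as in Lemma~\ref{lem:models}, depending only on $L$, so that the following holds. Assume that every pair in $\mathcal P_\rho$ has an $\eps$-model. Let $(q,R)\in\mathcal P_\rho$, and let $g,g'$ be $\eps$-models at $(q,R)$ and $(q,\rho)$. Then $|J(g)-J(g')|\le\frac1{20}$.
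\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:UC}]
Fix the constants of Lemma~\ref{lem:drift}. If $H$ fixes a large enough ball, depending only on $L$, then $F$ is the identity on so large a set that $\id$ is an $\eps$-model at $(0,r_0)$.

We claim that for $\rho=r_0,r_0+1,\dots$ every pair in $\mathcal P_\rho$ has an $\eps$-model with $|J-1|\le\frac14$. For $\rho=r_0$, all the pairs are $M$-close to $(0,r_0)$, and Lemma~\ref{lem:models}(a),(b) applies.

Assume the claim for $\rho$. Every pair in $\mathcal P_{\rho+1}$ is $M$-close to a pair in $\mathcal P_\rho$, so it has an $\eps$-model by Lemma~\ref{lem:models}(a). Given $(q,R)\in\mathcal P_{\rho+1}$, compare models along the chain
\[
(q,R),\qquad(q,\rho+1),\qquad(0,\rho+1),\qquad(0,r_0).
\]
Lemma~\ref{lem:drift} handles the outer steps and Lemma~\ref{lem:models}(b) the middle one. We get $|J-1|\le\frac1{20}+\eta+\frac1{20}\le\frac14$, which proves the claim.

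Thus there are $\eps$-models at arbitrarily large scales. By Lemma~\ref{lem:models}(d), the set $F(N)$ is unbounded, so $H$ has infinite image.
\end{proof}

\subsection{Proofs of the two lemmata}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:models}]
We start with an observation. Suppose that $n_iw(k_ih_{T_j})\to w(h_{T_j})$ in $L^1_{\rm loc}$ for every $j$, where $(n_i,k_i)\in\Z\times\widehat\B$. Then $k_i\to\id$, and $n_i=1$ for large $i$. Indeed, the triangles $\pi k_ih_{T_j}$ converge to $T_j$ in measure locally, hence in the Hausdorff sense by convexity. So $\pi k_i$, which is an affine function of $\pi$ or of $\pi\iota$, subconverges. Letting hexagons shrink to points shows that the limit is $\pi$. This forces $k_i\to\id$.

Suppose that (b), (c) or (d) fails for sequences $\eps_m\to0$ and $R_m\to\infty$. The models $g_m$ define a rescaling sequence $F_m$. By Theorem~\ref{thm:blow} and the observation, a subsequence has limit $(1,\id)$. By \eqref{eq:fillm}, the convergence is uniform on compact families of rectangles. This gives (c) and (d) for large $m$.

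The elements $s_m^{-1}s_{q_m',R_m'}$ stay in a compact subset of $\B$. Hence the sequence $(g_m's_m)^{-1}F^{(m)}s_m$ also has limit $(1,\id)$. It equals $\kappa_mF_m$ with $\kappa_m=s_m^{-1}g_m'^{-1}g_ms_m$. So $\kappa_m\to\id$ by Theorem~\ref{thm:blow}, which gives (b) for large $m$. Therefore (b), (c) and (d) hold for all small $\eps$ and large $r_0$.

By the observation, we can fix $\eps$ so small that every limit $(n,k)$ of a sequence defined by $\eps$-models has $n=1$, $k\in\B$ and $\frac23\le J(k)\le\frac32$. Suppose that (a) fails along $R_m\to\infty$. Take such a limit and put $g_m'=g_ms_mks_m^{-1}$. Then $\mathcal E(q_m',R_m';g_m')\to0$ and $\frac13\le J(g_m')\le3$.

A rectangle as in (c) satisfies $\|w(F\partial S)\|_{L^1}\le C_0R^3$. So the linear part of $g_m'$ satisfies $a^2b\le C_0+o(1)$, and dually $ab^2\le C_0+o(1)$. Hence $g_m'$ is an $\eps$-model for large $m$, a contradiction.
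\end{proof}

We now prepare the proof of Lemma~\ref{lem:drift}. We assume that $\eta$ is small and that $M$ and $r_0$ are large in terms of $L$. The constants $c,C$ below do not depend on these choices.

Call a subset of $N$ \emph{$r$-good} if there is an $\eps$-model $g_{q,r}$ at $(q,r)$ for each of its points $q$. Choose such models and set $G_r(q)=g_{q,r}(q)$. By Lemma~\ref{lem:models}(b),
\begin{equation}\label{eq:G}
d\big(G_r(q'),g_{q,r}(q')\big)\le\eta r\qquad\text{if } d(q,q')\le Mr .
\end{equation}
In particular, along $r$-good paths the map $G_r$ is $C$-Lipschitz up to an additive error $Cr$. The next lemma shows that it keeps fibres straight over distances much larger than $r$.

\begin{lem}\label{lem:straight}
There is $\delta=\delta(L)\in(0,\frac12)$ with the following property. Let $r\ge r_0$, and let $I$ be an $r$-good $X$-segment of length $\Lambda\in[r,r^{1+\delta}]$. If $q,q'\in I$ are at distance $s$, then $G_r(q)^{-1}G_r(q')=(x,y,p)$ satisfies
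\[
|p|\le Cr,\qquad |y|\le Cr\Lambda,\qquad cs-Cr\le|x|\le C(s+r).
\]
\end{lem}

\begin{proof}
Let $j$ be an integer depending on $L$, fixed below. Change the slope of $I$ by at most $1$ to make it admissible, and prolong it by $jr$. Call the new segment $I'$. Corresponding points of $I$ and $I'$ are at distance at most $C\sqrt\Lambda\le r$.

Let $t=(1-\delta)\log r$. For $y\in[0,r^2]$, lift $I'\cdot(0,y,0)$ to the level $t$ of the fin, and let $\mathcal C_y\subset\R^2$ be the image of this lift under $\pi\hat F$. By \eqref{eq:fin}, any two points of the lift are joined in the fin by a path of length at most $C+C\delta\log r$. By Lemma~\ref{lem:short}, we can fix $\delta$ so that
\begin{equation}\label{eq:hull}
\text{the convex hull of }\mathcal C_y\text{ has area at most }r^2 .
\end{equation}

Let $q\in I$ and $g=g_{q,r}$. In the strip $I'\cdot(\{0\}\times[0,r^2]\times\{0\})$, take consecutive rectangles $S_1,\dots,S_j$ of length $r$, starting at the point corresponding to $q$. The lateral faces of $S_i\times[0,t]$ have area at most $Cr^{3-\delta}$. So, by Lemma~\ref{lem:models}(c) and the bound on $\hat F^*\omega$, a part of the top face of area at least $cr^3$ is mapped by $\pi\hat F$ into $\pi gS_i$. The area element of the top face is comparable to $dx\,dy$. Hence $\mathcal C_y$ meets $\pi gS_i$ for a proportion at least $c_1=c_1(L)$ of the values of $y$.

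Fix $j\ge4/c_1$. On average, $\mathcal C_y$ meets at least four of the parallelograms $\pi gS_i$. So it meets at least three of them for all $y$ in a set $A_q\subset[0,r^2]$ of proportion at least $2/j$. Two of these three are not adjacent. For $y\in A_q$, the curve $\mathcal C_y$ therefore has a chord of horizontal extent at least $cr$, whose slope is within $Cr$ of the $p$-coordinate of $G_r(q)$.

Two such chords with slopes differing by at least $r$ have a convex hull of area at least $cr^3$. This is impossible by \eqref{eq:hull}. So $A_q\cap A_{q'}=\varnothing$ whenever the $p$-coordinates of $G_r(q)$ and $G_r(q')$ differ by at least $C'r$, for a suitable $C'=C'(L)$. Thus the $p$-coordinate takes at most $j/2$ values on $I$ that are pairwise $C'r$-separated. It changes by at most $Cr$ between points at distance $r$, so its oscillation on $I$ is at most $Cr$.

Finally, move along $I$ in steps of length $r$. By \eqref{eq:G}, each step multiplies $G_r$ on the right by $(ar,0,0)$ and by an element of size at most $\eta r$, where $c\le a\le C$. Summing these increments, and using the bound on $p$, gives the estimates for $x$ and $y$.
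\end{proof}

Let $V_r(q,h)$ denote the $y$-coordinate of $G_r(q)^{-1}G_r(q\cdot(0,h,0))$. If $G_r$ were an element $g\in\B$, this would equal $J(g)h$.

\begin{lem}\label{lem:step}
Let $\lambda\ge C$ and $r=R/\lambda^2\ge r_0$, and assume that $\lambda^3\le r^\delta$. If the ball $B_d(q,2\lambda R)$ is $r$-good, then
\[
|V_r(q,4R^2)-4V_r(q,R^2)|\le CR^2/\lambda .
\]
\end{lem}

\begin{proof}
Write $\Delta(\xi)=G_r(\xi)^{-1}G_r(\xi\cdot(0,R^2,0))=(x_\Delta,V,p_\Delta)$. At all the points used below, this element has size at most $CR$.

Let $d(q,\xi)\le20R$ and $\xi'=\xi\cdot(s,0,0)$, with $|s|\le\lambda R$. Then $\Delta(\xi')=A^{-1}\Delta(\xi)B$, where $A$ and $B$ are the increments of $G_r$ along two parallel $X$-segments. Lemma~\ref{lem:straight} applies to both, with $\Lambda=\lambda R\le r^{1+\delta}$. Since $r\Lambda=R^2/\lambda$, the group law gives
\[
V(\xi')=V(\xi)+p_\Delta(\xi)\,x_B+O(R^2/\lambda),
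\]
where $x_B$ is the $x$-coordinate of $B$. For $s=\lambda R$ we have $|x_B|\ge c\lambda R$, and so $|p_\Delta(\xi)|\le CR/\lambda$. For $|s|\le R$ we then obtain $|V(\xi')-V(\xi)|\le CR^2/\lambda$.

Dually, $|x_\Delta|\le CR/\lambda$, and $x_\Delta p_\Delta-V$ changes by at most $CR^2/\lambda$ along $P$-segments of length $R$. Hence the same is true of $V$.

The element $(0,R^2,0)$ is the commutator of $(0,0,R)$ and $(R,0,0)$. Therefore
\[
V(q\cdot(0,iR^2,0))=V(q)+O(R^2/\lambda),\qquad i=0,\dots,3 .
\]
The number $V_r(q,4R^2)$ is the $y$-coordinate of the product of the four corresponding elements $\Delta$. The cross terms in this product are $O(R^2/\lambda^2)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Let $i_0$ be a large integer depending on $L$, and take $M\ge2^{2i_0+2}$. Put $n=\lfloor\log_2(\rho/R)\rfloor$. If $n\le2i_0$, the pair $(q,\rho)$ is $M$-close to $(q,R)$, and Lemma~\ref{lem:models}(b) suffices. Otherwise, for $i_0\le i\le n-i_0$ set
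\[
R_i=2^iR,\qquad\lambda_i=2^{\frac\delta6\min(i,\,n-i)},\qquad r_i=R_i/\lambda_i^2 .
\]
Then $r_i\ge2^{i/2}R\ge4R$ and $\lambda_i^3\le r_i^\delta$. For $i_0\ge6$ we also have $4\lambda_i^2\le\sqrt{\rho/R_i}$. It follows that
\[
d(0,q)+2\lambda_iR_i\le\rho+\sqrt{\rho R}+\tfrac12\sqrt{\rho r_i}\le\rho+\sqrt{\rho r_i}.
\]
So $B_d(q,2\lambda_iR_i)$ is $r_i$-good, and Lemma~\ref{lem:step} applies.

Let $J_i=V_{r_i}(q,R_i^2)/R_i^2$. We have $1\le r_{i+1}/r_i\le4$, so $G_{r_i}$ and $G_{r_{i+1}}$ differ by at most $r_i$, by Lemma~\ref{lem:models}(b). Replacing one by the other changes $V(q,R_{i+1}^2)$ by at most $Cr_iR_i$. Together with Lemma~\ref{lem:step}, this gives $|J_{i+1}-J_i|\le C/\lambda_i$. Summing,
\[
|J_{n-i_0}-J_{i_0}|\le C2^{-\delta i_0/6}.
\]
The pairs that define $J_{i_0}$ are $M$-close to $(q,R)$, and those that define $J_{n-i_0}$ are $M$-close to $(q,\rho)$. By Lemma~\ref{lem:models}(b), if $\eta\le 2^{-i_0}$ then
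\[
|J_{i_0}-J(g)|+|J_{n-i_0}-J(g')|\le C2^{i_0}\eta .
\]
Choose first $i_0$, and then $\eta$, so that the two bounds add up to at most $\frac1{20}$.
\end{proof}

\end{document}
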